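\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\def\E{\mathbb E}
\def\F{\mathbb F}
\def\R{\mathbb R}
\def\bG{\mathbf G}
\def\bT{\mathbf T}
\def\bS{\mathbf S}
\def\bD{\mathbf D}
\def\bC{\mathbf C}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\def\St{\mathrm{St}}
\def\op{\mathrm{op}}
\def\tr{\operatorname{tr}}
\def\la{\langle}
\def\ra{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On Ree groups and product-free sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set of elements of a group is product-free when the product of two of its members never lies in it. By a theorem of Kedlaya, every non-trivial group of order $n$ has a product-free subset of size $cn^{11/14}$, and Gowers showed that the exponent cannot be raised beyond $8/9$. We lower Gowers's exponent to $31/35$: in the Ree groups ${}^2G_2(3^m)$ with $m$ prime, product-free sets have size at most $n^{31/35}(\log n)^{O(1)}$. The main step is a fourth moment estimate for the smallest representation of these groups, derived from generic vanishing for perverse sheaves on tori.
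\end{abstract}

\maketitle

\section{Introduction}

Babai and S\'os \cite{BS} raised the problem of how large a product-free set, meaning a set $A$ with $AA\cap A=\emptyset$, one is sure to find in a non-trivial group of order $n$. Their construction gives size $cn^{4/7}$, and Kedlaya \cite{K1} improved this to $cn^{11/14}$. Both bounds use the classification of finite simple groups.

In the other direction, Gowers \cite{Gow} proved that a product-free set has size at most $n/D^{1/3}$, where $D$ is the least dimension of a non-trivial representation. For $\mathrm{PSL}_2(q)$ this is $O(n^{8/9})$, so product-free sets of positive density need not exist. Palac\'in \cite{Pal} later explained this conclusion in terms of compactifications of ultraproducts. The quantitative problem is to locate the true exponent between $11/14$ and $8/9$; see \cite{K2,Gr}. To our knowledge neither end has moved since.

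Gowers's inequality alone cannot go below $8/9$, because the classification gives $D=O(n^{1/3})$ in every group. It has been surpassed in groups of large rank \cite{Eb,KLM,EKLM}, but finite simple groups of large rank have product-free sets of size $n^{1-o(1)}$. The purpose of this paper is to surpass it in a family of bounded rank, by enough to improve the exponent.

\begin{theorem}\label{T:main}
There is an absolute constant $C$ with the following property. Let $m$ be an odd prime and let $G={}^2G_2(3^m)$ have order $n$. Then every product-free subset of $G$ has size at most $n^{31/35}(\log n)^C$.
\end{theorem}

Hence the exponent in the problem of Babai and S\'os lies in $[11/14,\,31/35]$. We do not determine it. The Ree groups are the worst case in Kedlaya's theorem, and Gowers's inequality gives only $O(n^{19/21})$ for them.

Put $q=3^m$. The group $G$ has a single irreducible representation $V$ of dimension $q^2-q+1$, and all its other non-trivial ones have dimension $\gg q^{5/2}$. So only $V$ needs attention. Its tensor square has about $2q/3$ isotypic components, and we show that no subspace of $V$ has a square concentrated on few of them, apart from the Steinberg component.

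\begin{theorem}\label{T:sub}
Let $m$ be a sufficiently large prime and let $X$ be an orthogonal projection of rank $k$ on $V$. Write $P_\sigma$ for the isotypic projections of $V\otimes V$. Then
$$
\sum_{\sigma\ne 1,\St}\big(\tr P_\sigma(X\otimes X)\big)^2\ll k^{8/3}q^{-1/2}+k^4q^{-1}.
$$
\end{theorem}

The proof compares the expansions of an invariant of $V^{\otimes4}$ along two different pairings of the factors. Combining such a comparison with positivity is an idea of Bernstein and Reznikov \cite{BR}. We never compute the matrix relating the two expansions. In Section \ref{S:con} we use the vanishing theorem of \cite{GL,FFK} to show that its entries are no larger than their average, away from finitely many cosets of subtori. In Section \ref{S:cross} an integrality argument shows that these cosets carry either all of the mass or almost none of it, and a dimension count excludes the first case. A third moment, in the spirit of Karatsuba's method for character sums \cite{Kar}, then gives Theorem \ref{T:sub}.

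Section \ref{S:PF} deduces Theorem \ref{T:main}. There the Steinberg component is treated by asking how the set meets the cosets of point stabilizers, a distinction that also underlies \cite{Eb,KLM}.

\section{The small Ree groups}

Throughout, $m$ is odd, $q=3^m$ is large, $d=q^2-q+1$, and implied constants do not depend on $m$. For operators, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ are the Hilbert--Schmidt inner product and norm, and $\|\cdot\|_\op$ is the operator norm.

\subsection{Characters}
Let $\bG$ be the simple group of type $G_2$ over $\overline\F_3$, with standard maximal torus $\bT$ and Weyl group $W$. Let $\phi$ be the special isogeny whose square is the Frobenius map over $\F_3$. Put $F=\phi^m$. Then $G=\bG^F$ has order $q^3(q^3+1)(q-1)$.

The group $\bT^{wF}$ is cyclic of order $q-1$ for six elements $w\in W$, is $C_2\times C_{(q+1)/2}$ for two, and has odd order for the other four. Let $\bT_1$ and $\bT_2$ denote $\bT$ equipped with an endomorphism $wF$ of the first and second kind respectively, which we again call $F$. Its characteristic polynomials on the cocharacter lattice are $x^2-q$ and $x^2+q$. Put $T_i=\bT_i^F$ and $\Xi=\widehat T_1\sqcup\widehat T_2$. We call $\theta\in\Xi$ \emph{generic} if $\theta^2\neq1$, and write $\eta$ for the character of $T_1$ of order two.

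For a character $\theta$ of any $\bT^{wF}$, let $R_\theta$ be the Deligne--Lusztig character, and let $\widetilde R_\theta(g)$ be the sum of $\theta(t)$ over those $t\in\bT^{wF}$ that are conjugate in $\bG$ to the semisimple part of $g$. Both functions are real, as $-1\in W$. The following is contained in \cite{Ward} and \cite[\S11]{DL}.

\begin{fact}\label{F:Ward}
Let $B=U\rtimes T_1$ be a Borel subgroup of $G$.
\begin{enumerate}[$(i)$]\item $G$ is doubly transitive on the $q^3+1$ points of $\Omega=G/B$, and distinct conjugates of $U$ meet trivially. The centre of $U$ is $(\F_q,+)$, with $T_1\cong\F_q^*$ acting by multiplication. Its non-trivial elements lie in one class $\mathcal Z$ of $G$.
\item $\mathrm{Ind}_B^G1=1+\St$ and $\mathrm{Ind}_B^G\eta=\xi+\xi'$, where $\St,\xi,\xi'$ are irreducible of degrees $q^3,d,qd$. All irreducible characters except $1$ and $\xi$ have degree $\gg q^{5/2}$.
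\item For $\theta\in\widehat T_i$ we have $R_\theta=r_i\widetilde R_\theta$, and the values of $\xi,r_1,r_2$ are as follows.
$$
\begin{array}{l|c|c|c|c}
g&\text{density in }G&\xi&r_1&r_2\\\hline
1&|G|^{-1}&d&q^3+1&(1-q)d\\
\mathcal Z&q^{-3}&1-q&1&1-2q\\
\text{others of order }3&q^{-2}&1&1&1\\
\text{order }9&q^{-1}&1&1&1\\
\text{order }2&(q^3-q)^{-1}&-1&q+1&1-q\\
\text{order }6&q^{-1}&-1&1&1\\
\text{regular semisimple}&\text{the rest}&\#\{y:y^2=g\}-1&1&1
\end{array}
$$
\item For all but $O(1)$ pairs $(w,\theta)$, including those with $\theta\in\Xi$ generic, $\pm R_\theta$ is an irreducible character $\sigma_\theta$. It arises from exactly twelve pairs, forming a $W$-orbit, and is orthogonal to the characters of all other pairs. Moreover $R_\theta=\widetilde R_\theta$ on regular semisimple elements, and the remaining elements contribute $O(1/q)$ to $\E_g R_\theta(g)^2$.
\end{enumerate}
\end{fact}

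\subsection{The tensor square}
Realize $\mathrm{Ind}_B^G\eta$ by signed permutation matrices on $\R^\Omega$, and let $(\pi,V)$ be the real subrepresentation with character $\xi$. Let $u_x\in V$ be $\sqrt{q+1}$ times the projection of the basis vector of $x\in\Omega$. Double transitivity gives
\begin{equation}\label{E:lines}
gu_x=\pm u_{gx},\quad |u_x|=1,\quad |\la u_x,u_y\ra|=\frac1q\ \ (x\neq y),\quad \sum_xu_xu_x^{\mathsf T}=(q+1)I .
\end{equation}
The table gives $\la\xi,\xi\ra_B=2$, so $u_x^\perp$ is absolutely irreducible under the stabilizer of $x$.

\begin{lemma}\label{L:square}
The constituents of $V\otimes V$ are $1$, $\St$ and $\xi'$, once each, the $(q-3)/2$ characters $\sigma_\theta$ with $\theta\in\widehat T_1$ generic, once each, and the $(q-3)/6$ characters $\sigma_\theta$ with $\theta\in\widehat T_2$ generic, three times each. The constituent $\xi'$ lies in $\Lambda^2V$.
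\end{lemma}
\begin{proof}
From the table, $\la\xi^2,R_\theta\ra$ equals $2$ for the trivial character of $T_1$, equals $1$ for the other characters of $T_1$, and equals $-3$ for generic $\theta\in\widehat T_2$. Also $\la\xi^2,\xi\ra=0$. The degrees so obtained add up to $d^2$.

Summing over the centre of $U$, the operator $\sum_{z\in\F_q^*}\eta(z)\pi(z)$ is non-zero and transforms under $B$ by $\eta$. It is antisymmetric because $q\equiv3\pmod4$. This gives the last claim.
\end{proof}

We refer to these $\sigma_\theta$ as the \emph{generic constituents}. Every non-trivial constituent has degree $q^3+O(q^2)$. The Gram matrix of the vectors $u_x\otimes u_x$ is given by \eqref{E:lines}, and diagonalizing it yields
\begin{equation}\label{E:St}
\sum_x(u_x\otimes u_x)(u_x\otimes u_x)^{\mathsf T}=(q+1)P_1+(1-q^{-2})P_\St .
\end{equation}
In particular,
\begin{equation}\label{E:l4}
\sum_x\la v,u_x\ra^4\le2|v|^4\qquad(v\in V).
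\end{equation}

\subsection{Crossing}
The symmetric group $S_4$ acts isometrically on $\mathrm{End}(V\otimes V)=V^{\otimes4}$, commuting with $G$. We write $Z\mapsto Z^\natural$ for the transposition $(2\,3)$, so that
$$
\la Z^\natural(v_1\otimes v_2),v_3\otimes v_4\ra=\la Z(v_1\otimes v_3),v_2\otimes v_4\ra .
$$
Then $P_1^\natural=I/d$, and $(\pi(g)\otimes\pi(g))^\natural$ is the symmetric rank one operator attached to $\pi(g)$, viewed as a vector of $V\otimes V$. The left side of \eqref{E:St} is fixed by $\natural$, so $P_\St^\natural$ acts by a scalar $O(1/q)$ on each constituent $\sigma\neq1,\St$. Since $\la P_\sigma^\natural,P_\tau\ra=\la P_\sigma,P_\tau^\natural\ra$, we obtain for such $\sigma$ that
\begin{equation}\label{E:special}
P_\sigma^\natural\text{ acts by }O(q)\text{ on the constituent }1,\text{ and by }O(1/q)\text{ on }\St .
\end{equation}

Put $\pi_2(g)=\pi(g)\otimes\pi(g)-P_1$. For $\theta,\theta'\in\Xi$ define
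$$
P_\theta=\frac{R_\theta(1)}{|G|}\sum_{g}R_\theta(g)\pi_2(g),\qquad N(\theta,\theta')=q^{-3}\|P_{\theta'}P_\theta^\natural\|^2 .
$$
The operators $P_\theta$ and $P_\theta^\natural$ are real and symmetric. If $\theta$ is generic then $P_\theta=P_{\sigma_\theta}$. Otherwise $P_\theta$ is a bounded combination of $P_\St$ and $P_{\xi'}$, and $P_\eta=(1+1/q)P_{\xi'}$. (The symbol $P_1$ always refers to the trivial constituent.) Bessel's inequality gives
\begin{equation}\label{E:Bessel}
\sum_{\theta\in\Xi}|\la P_\theta^\natural,Z\ra|^2\ll q^3\|Z\|^2 .
\end{equation}
All row and column sums of $N$ are $O(1)$. For rows this holds because $\|P_\theta^\natural\|^2\ll q^3$. For columns, apply \eqref{E:Bessel} to an orthonormal basis of the $G$-endomorphisms of an isotypic component, which has at most nine elements.

\section{Constructible functions and Mellin transforms}\label{S:con}

\subsection{Cohomological preliminaries}
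We work with $\overline{\mathbb Q}_\ell$-sheaves of geometric origin, where $\ell\neq3$, and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Our varieties are built from $\bG$ and the tori above. Each carries an endomorphism $F$ which is a fixed finite map composed with a large power of Frobenius, and some power $F^{2j}$ is the Frobenius map over $\F_{q^j}$.

For large $m$ the Lefschetz trace formula holds for $F$, uniformly in the sheaf \cite{Var}. Deligne's theory of weights \cite{Del,BBD} applies through $F^{2j}$, and an eigenvalue of $F$ of weight $i$ has modulus $q^{i/4}$. A fixed $F$-stable subvariety of dimension $s$ has $O(q^{s/2})$ fixed points.

If a simple perverse sheaf $\cM$ on $Y$ satisfies $F^*\cM\cong\cM$, we scale the isomorphism so that $\cM$ is pure of weight zero, and write $t_\cM$ for the trace function on $Y^F$. For sheaves in a fixed finite set we have the usual orthogonality relations
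\begin{equation}\label{E:orth}
\sum_{y\in Y^F}t_\cM(y)\overline{t_{\cM'}(y)}=\delta_{\cM,\cM'}+O(q^{-1/4}).
\end{equation}
Indeed, on the open part of a common support this follows from Schur's lemma and Deligne's bound. The support condition makes the smaller strata negligible, and the case of different supports follows by Cauchy--Schwarz.

\begin{definition}
A family of functions $f:Y^F\to\mathbb C$, one for each $m$, is \emph{constructible} if each $f$ is a linear combination of functions $t_\cM$, with $\cM$ in a finite set independent of $m$. The coefficients are arbitrary and may depend on $m$.
\end{definition}

The trace function of a fixed complex is constructible, since the Jordan--H\"older factors moved by $F$ contribute nothing to it. Hence constructible functions are closed under products, pull-backs, and summation along the fibres of $F$-equivariant morphisms.

A \emph{Kummer sheaf} on a torus $\bD$ is a rank one local system of finite order prime to $3$. The $F$-stable ones correspond to the characters of $\bD^F$.

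\begin{fact}\label{F:sheaf}
Let $\bD$ be a torus, $Y$ a smooth variety, and $\cL$ a variable Kummer sheaf on $\bD$.
\begin{enumerate}[$(i)$]
\item For a perverse sheaf $\cM$ on $\bD$ there are $e\ge1$ and finitely many non-trivial subtori such that $H^i_c(\bD,\cM\otimes\cL)=0$ for all $i\neq0$, unless $\cL^e$ is trivial on one of these subtori.
\item Let $\cM$ be a complex on $Y\times\bD$ and let $p$ be the projection to $Y$. The stalks of $p_!(\cM\otimes\cL)$ have dimension bounded independently of $\cL$, and its cohomology sheaves are lisse on a dense open set independent of $\cL$.
\item Let $p$ be smooth with connected fibres of dimension $s$, and let $\cM$ be a simple perverse sheaf on its source. Then $p_!\cM$ lies in perverse degrees $\le s-1$, unless $\cM$ is a shifted pull-back along $p$.
\end{enumerate}
\end{fact}

Part $(i)$ is generic vanishing for tori \cite{GL}, \cite[Chapter 2]{FFK}, and part $(iii)$ is in \cite[\S4.2]{BBD}. For $(ii)$ see \cite{QST,Org}. The open set is uniform because alterations reduce the statement to the complement of a relative normal crossings divisor, along which all the sheaves $\cM\otimes\cL$ are tame.

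\subsection{Generic values}
Let $\bD$ be a product of copies of $\bT_1$ and $\bT_2$. We call its $F$-stable subtori \emph{stable}; they do not depend on $m$. As $x^2\pm q$ is irreducible over $\mathbb Q$, a stable subtorus has even dimension, and its projection to each factor is trivial or onto. For a stable $\bS$ put
$$
\bS^\perp=\{\theta\in\widehat{\bD^F}:\theta^2\text{ is trivial on }\bS^F\}.
$$
If $m$ is prime then all odd prime factors of $q^2-1$ exceed $m$, while the Sylow $2$-subgroup of $\bD^F$ has exponent two. So for large prime $m$, a character of bounded order has order at most two. This is our only use of primality.

\begin{proposition}\label{P:generic}
Let $\bC$ be a point or one of $\bT_1,\bT_2$, let $f$ be constructible on $\bC\times\bD$, and put $\hat f(c,\theta)=\sum_tf(c,t)\theta(t)$. Let $\bS_0$ be a stable subtorus of $\bD$. There is a finite set $\cS$ of stable subtori properly containing $\bS_0$ such that, for all large primes $m$,
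$$
|\hat f(c,\theta)|\ll\E_{c'\in\bC^F}\E_{\theta'\in\bS_0^\perp}|\hat f(c',\theta')|\qquad\text{for }\theta\in\bS_0^\perp\setminus\bigcup_{\bS\in\cS}\bS^\perp .
$$
When $\bC$ is a torus, $O(q^{1/2})$ values of $c$, independent of $\theta$, are excluded.
\end{proposition}
\begin{proof}
The group $\bS_0^\perp$ is a union of boundedly many translates of the dual of $(\bD/\bS_0)^F$ by characters of order at most two. We treat each translate separately, twisting $f$ and pushing it forward to $\bD/\bS_0$. Thus we may replace $\bD$ by this quotient and take $\bS_0$ trivial.

Write $f=\sum_jc_jt_j$, where $t_j=t_{\cM_j}$ with the $\cM_j$ distinct, and put $r=\dim\bC$. Restrict to an $F$-stable dense open set $\bC^0$, independent of $m$, on which Fact \ref{F:sheaf}$(ii)$ holds for every $\cM_j$ and over which every $\cM_j$ either vanishes or has dominant support. Discard those that vanish. Choose $c_0\in\bC^0$ so that each $\cM_j|_{\{c_0\}\times\bD}[-r]$ is perverse, and apply Fact \ref{F:sheaf}$(i)$ to these restrictions. For any $\cL$ that is not excluded, $p_!(\cM_j\otimes\cL)$ is concentrated in degree $-r$ at $c_0$, and hence on all of $\bC^0$. Its weights are $\le0$, so
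\begin{equation}\label{E:tj}
|\hat t_j(c,\theta)|\ll q^{-r/4}.
\end{equation}

Call $\cM_j$ \emph{degenerate} if some Kummer twist of it is a shifted pull-back from $\bC^0\times\bD/\bS$ for a non-trivial subtorus $\bS$. Then $p_!(\cM_j\otimes\cL)=0$ unless $\cL|_\bS$ is one particular sheaf, and we exclude these $\cL$ as well.

The map $F$ acts on subtori through a finite group. After enlarging $e$, we may therefore replace each subtorus met so far by the stable subtorus it generates. Call $\theta$ \emph{exceptional} if $\theta^e$ is trivial on $\bS^F$ for one of these finitely many $\bS$. For large prime $m$ this implies $\theta\in\bS^\perp$.

We claim that a non-degenerate $\cM_j$ has little mass on exceptional characters. These form boundedly many cosets $\theta_0\widehat{(\bD/\bS)^F}$. Fix one, put $s=\dim\bS$, and let $\mathcal K$ be the proper push-forward of $\cM_j\otimes\cL_{\theta_0}$ to $\bC^0\times\bD/\bS$. Up to Kummer twists there are only finitely many such complexes. By Fact \ref{F:sheaf}$(iii)$, the sheaf $\mathcal H^i(\mathcal K)$ is supported in dimension $\le s-1-i$, and it has weights $\le i$. So Plancherel's formula gives
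$$
\frac1{|\bD^F|}\sum_c\sum_{\theta\text{ in the coset}}|\hat t_j(c,\theta)|^2=\frac1{|\bS^F|}\sum|t_{\mathcal K}|^2\ll q^{-s/2}q^{(s-1)/2}=q^{-1/2}.
$$

Let $\lambda$ be the largest $|c_j|$ with $\cM_j$ non-degenerate. By \eqref{E:tj}, we have $|\hat f|\ll\lambda q^{-r/4}$ at non-exceptional characters. The claim and \eqref{E:orth} give
$$
\lambda^2\ll\sum_c\E_\theta|\hat f(c,\theta)|^2\,1_{\theta\text{ not exceptional}}\ll\lambda q^{-r/4}\cdot q^{r/2}\,\E|\hat f| .
$$
Hence $\lambda q^{-r/4}\ll\E|\hat f|$, as required.
\end{proof}

\subsection{Functions attached to the group}\label{SS:fun}
A \emph{counting function} on $G$ counts the $F$-fixed points in the fibres of a fixed $\phi$-equivariant morphism to $\bG$ defined over $\F_3$. The constant $q$, the number of square roots, and the indicator function of each row of the table in Fact \ref{F:Ward} are integer combinations of counting functions. For $\mathcal Z$, count the Borel subgroups whose unipotent radical has $g\neq1$ in its centre. Therefore $\xi$, $r_1$ and $r_2$ are integer combinations of counting functions.

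The trace of a product of operators $\pi_2(g_i)$ and $\pi_2(g_i)^\natural$ is an integer polynomial in $1/d$ and in values of $\xi$ at words in the $g_i$. It follows that the trace of a product of operators $P_{\theta_i}$ and $P_{\theta_i}^\natural$ is the Mellin transform of a constructible function on a product of tori. This remains true if we multiply such traces, identify some of the characters, or sum over some of them. So Proposition \ref{P:generic} applies to $N$, and to the functions $\Phi$ and $\kappa$ defined below.

\section{Crossing estimates}\label{S:cross}

\subsection{A dichotomy}
Call a subtorus of $\bT\times\bT$ \emph{oblique} if it has dimension two and projects onto both factors. Fix a finite set $\cS$ of oblique subtori, invariant under $W\times W$ and $\phi$. If $\bS\in\cS$ is stable in $\bT_i\times\bT_j$, then $i=j$, by comparing characteristic polynomials. The set $\bS^\perp$ has $O(1)$ elements in each row and column, and two different sets $\bS^\perp$ share $O(1)$ elements.

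For every odd $m$, let $\mu=q^{-1}\sum N(\theta,\theta')$, where the sum has one term for each pair of generic constituents $(\sigma_\theta,\sigma_{\theta'})$ with $(\theta,\theta')$ in one of the sets $\bS^\perp$. For $\bS\in\cS$ stable in $\bT_1\times\bT_1$ and $j\in\{1,2\}$, let $\mu_{\bS,j}=q^{-1}\sum N(\theta,\theta')$, summed over all pairs whose $j$th power is trivial on $\bS^F$.

\begin{lemma}\label{L:dich}
Each of the quantities $\mu$ and $\mu_{\bS,j}$ is either $O(q^{-1/4})$ for all odd $m$, or $1+O(q^{-1/4})$ for all odd $m$.
\end{lemma}
\begin{proof}
First, they all lie in $[0,1+O(1/q)]$. For $\mu$ this follows from $\sum_\sigma\|P_\sigma^\natural\|^2=d^2$. For $\mu_{\bS,j}$, note that the sum of $N$ over $\widehat T_1\times\widehat T_1$ is at most $2q+O(1)$, and that inverting the second coordinate preserves $N$ but moves $\bS$.

Next we replace $N$ by a function defined uniformly for all the tori. For characters $\theta$ of $\bT^{wF}$ and $\theta'$ of $\bT^{w'F}$, put
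$$
\widetilde P_\theta=q^{-4}\sum_g\widetilde R_\theta(g)\pi_2(g),\qquad\widetilde N(\theta,\theta')=q^{-3}\|\widetilde P_{\theta'}\widetilde P_\theta^\natural\|^2 .
$$
The eigenvalue of $\widetilde P_\theta$ on a non-trivial constituent $\tau$ is $(1+O(1/q))\la\widetilde R_\theta,\tau\ra$. As $\widetilde R_\theta$ is bounded, we always have $\widetilde N\ll1$.

Suppose $\theta$ is as in Fact \ref{F:Ward}$(iv)$. On the elements that are not regular semisimple, each of $\widetilde R_\theta$, $R_\theta$ and $\tau$ has $L^2$-norm $O(q^{-1/2})$. So $\la\widetilde R_\theta-R_\theta,\tau\ra\ll1/q$, and $\widetilde P_\theta$ is within $O(1/q)$ of $\pm P_{\sigma_\theta}$ in operator norm. Here $P_{\sigma_\theta}=0$ for the tori of odd order. Therefore, outside $O(1)$ rows and columns, $\widetilde N=N+O(q^{-1/2})$, where $N$ is read as zero if either torus has odd order. Writing $F'=(wF,w'F)$, we conclude that
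\begin{equation}\label{E:mu}
\mu=\E_{w,w'\in W}\sum_{\substack{\bS\in\cS\\F'\bS=\bS}}\ \frac1q\sum_{(\theta,\theta')^2|_{\bS^{F'}}=1}\widetilde N(\theta,\theta')+O(q^{-1/2}).
\end{equation}

By \S\ref{SS:fun}, the number $d^4q^{19}\widetilde N(\theta,\theta')$ is a fixed integer combination of sums $\sum_{y\in Y^{F'}}(\theta,\theta')(h(y))$. Here $Y$ is a variety over $\F_3$ with actions of $\phi$ and $W\times W$, and $h:Y\to\bT\times\bT$ is equivariant. Explicitly, $Y$ has four torus coordinates $t_1,t_2,t_1',t_2'$ coming from the four factors $\widetilde R$, the group $W\times W$ acts only on these, and $h=(t_1t_2,t_1't_2')$.

The sum of $(\theta,\theta')(t)$ over the characters in \eqref{E:mu} equals
$$
\frac{|(\bT\times\bT)^{F'}|}{|\bS^{F'}|}\,\#\{s\in\bS^{F'}:s^2=t\},
$$
and the fraction is $q(1+O(q^{-1/2}))$. Put $Y'=\bigsqcup_{\bS\in\cS}\{(y,s)\in Y\times\bS:h(y)=s^2\}$. By the trace formula, the average of $|Y'^{F'}|$ over $w,w'$ is the alternating trace of $\phi^m$ on $H^*_c(Y')^{W\times W}$. Since every term of \eqref{E:mu} is bounded, we obtain
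$$
\mu=\sum_ie_i\omega_i^m+O(q^{-1/2}),
$$
with integers $e_i$ and numbers $\omega_i$ independent of $m$, where each $|\omega_i|$ is a power of $3^{1/4}$. The same argument, without the average over $W\times W$, gives such a formula for $\mu_{\bS,j}$.

As $m$ is odd, we may assume that the $\omega_i^2$ are distinct and the $e_i$ are non-zero. Boundedness forces $|\omega_i|\le1$, and the terms with $|\omega_i|<1$ are $O(q^{-1/4})$. The mean square of the remaining terms over odd $m$ is $\sum e_i^2$, which is at most $1$. So either no term remains, or there is a single term of modulus one, which by non-negativity is identically $1$.
\end{proof}

\begin{lemma}\label{L:mu}
We have $\mu\ll q^{-1/4}$.
\end{lemma}
\begin{proof}
Otherwise $\mu=1+o(1)$. The constituents coming from $T_2$ contribute at most $1/2+o(1)$ to it, so some $\mu_{\bS,2}$ is not $o(1)$, and hence equals $1+o(1)$. The group $\bS^F$ has order $q-1$, which is twice an odd number. So $\bS^\perp$ is a union of two cosets of the annihilator of $\bS^F$. By Lemma \ref{L:dich} for $\mu_{\bS,1}$, the sum of $N$ over one of these cosets is $(1+o(1))q$.

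This coset has $q-1$ elements. By the symmetry $\theta'\mapsto\theta'^{-1}$, all but $O(1)$ of its rows carry mass at most $1+o(1)$. It therefore meets more than half of the rows, and being a coset it meets each row exactly once. Put $e_\sigma=P_\sigma/\|P_\sigma\|$. We have shown that for all but $o(q)$ of the $(q-3)/2$ generic constituents $\sigma$ coming from $T_1$, there is a $\tau$ of the same kind with $e_\sigma^\natural=\pm e_\tau+o(1)$.

These constituents have multiplicity one, so $(1\,2)$ acts on $e_\sigma$ and $e_\tau$ by signs, and the Klein four-group fixes them. As $(1\,2)(2\,3)$ has order three, it follows that $\tau=\sigma$, and then that $e_\sigma$ is within $o(1)$ of an $A_4$-invariant vector. Thus $(V^{\otimes4})^{G\times A_4}$ has dimension at least $(1/2-o(1))q$. But by the table this dimension is
$$
\tfrac1{12}\,\E_g\big(\xi(g)^4+3\xi(g^2)^2+8\xi(g^3)\xi(g)\big)=\tfrac1{12}(2q+3q)+O(1),
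$$
and $5/12<1/2$.
\end{proof}

From now on $m$ is a large prime.

\begin{proposition}\label{P:sup}
There is a set $\cE$ of pairs of generic characters, with $O(1)$ elements in each row and column, such that $N\ll q^{-1/4}$ on $\cE$, and $N\ll q^{-1}$ on every other pair having at least one generic coordinate.
\end{proposition}
\begin{proof}
The mean of $N$ on $\widehat T_i\times\widehat T_j$ is $O(1/q)$. By Proposition \ref{P:generic}, we have $N\ll1/q$ outside finitely many sets $\bS^\perp$. If $\bS$ is the whole torus, then $\bS^\perp$ consists of the pairs with no generic coordinate. Otherwise $\bS$ is a factor or is oblique. In the first case the mean of $N$ on $\bS^\perp$ is $O(1/q)$. In the second it is $O(q^{-1/4})$, by Lemma \ref{L:mu} for an invariant finite family containing $\bS$. In both cases we apply Proposition \ref{P:generic} again with $\bS_0=\bS$. Finally, if $\bS$ is oblique, then either both coordinates of a member of $\bS^\perp$ are generic or neither is.
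\end{proof}

\subsection{Triple correlations}
For $\psi_1,\psi_2,\psi_3\in\Xi$ put
$$
\Phi(\psi_1,\psi_2,\psi_3)=q^{-9}\Big\|\sum_{\theta\in\Xi}P_{\psi_1}P_\theta^\natural\otimes P_{\psi_2}P_\theta^\natural\otimes P_{\psi_3}P_\theta^\natural\Big\|^2=\sum_{\theta,\theta'}\prod_{i=1}^3\gamma_{\theta\theta'}(\psi_i),
$$
where $\gamma_{\theta\theta'}(\psi)=q^{-3}\la P_\psi P_\theta^\natural,P_\psi P_{\theta'}^\natural\ra$. Note that $\gamma_{\theta\theta'}(\psi)^2\le N(\theta,\psi)N(\theta',\psi)$.

Call a set of triples \emph{very thin} if each coordinate determines the triple up to $O(1)$ choices. Call it \emph{thin} if it is a union of $O(1)$ sets, in each of which there are two coordinates that determine one another up to $O(1)$ choices once the third is fixed. For a non-negative vector $a$, the sum of $a_{\psi_1}a_{\psi_2}a_{\psi_3}$ is $O(\|a\|_3^3)$ over a very thin set, and $O(\|a\|_1\|a\|_2^2)$ over a thin set.

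\begin{proposition}\label{P:triple}
On triples of generic characters, $\Phi\ll q^{-2}$ outside a thin set, and $\Phi\ll q^{-5/4}$ outside a very thin set.
\end{proposition}
\begin{proof}
The sum of $\Phi$ over all triples is
$$
\ll q^{-9}\Big\|\sum_\theta(P_\theta^\natural)^{\otimes3}\Big\|^2=q^{-9}\sum_{\theta,\theta'}\la P_\theta,P_{\theta'}\ra^3\ll q .
$$
By Proposition \ref{P:generic}, we have $\Phi\ll q^{-2}$ outside finitely many sets $\bS^\perp$. We may ignore any $\bS$ containing a factor, as then $\bS^\perp$ has no generic triple. The remaining sets $\bS^\perp$ are thin if $\dim\bS=2$, and very thin if $\dim\bS=4$. By a second application of Proposition \ref{P:generic}, it suffices to show that $\Phi$ has mean $O(q^{-5/4})$ on $\bS^\perp$ when $\dim\bS=2$.

Suppose first that $\bS$ projects trivially to one factor, say the third. Summing over $\psi_3$ as above gives
$$
\sum_{\psi_3}\Phi(\psi_1,\psi_2,\psi_3)\ll\sum_\theta N(\theta,\psi_1)N(\theta,\psi_2).
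$$
This is always $O(1)$, and it is $O(q^{-1/4})$ if $\psi_1$ or $\psi_2$ is generic. The bound on the mean follows.

Now suppose that $\bS$ projects onto all three factors. On each of the two tori write $\gamma_{\theta\theta'}(\psi)=\sum_c\kappa_{\theta\theta'}(c)\psi(c)$. By orthogonality of characters and H\"older's inequality,
\begin{equation}\label{E:kappa}
\E_{\bS^\perp}\Phi\le\sum_{\theta,\theta'}\sum_{s\in\bS^F}\prod_{i=1}^3|\kappa_{\theta\theta'}(s_i^2)|\ll\sum_{\theta,\theta'}\sum_{c\in T_1\sqcup T_2}|\kappa_{\theta\theta'}(c)|^3 .
\end{equation}
We have $\kappa_{\theta\theta'}(c)=q^{-3}\la ZP_\theta^\natural,P_{\theta'}^\natural\ra$, where $Z=\E_\psi\overline{\psi(c)}P_\psi^2$ has operator norm $O(1/q)$. So \eqref{E:Bessel} gives $\sum_{\theta'}|\kappa_{\theta\theta'}(c)|^2\ll q^{-2}$ for all $\theta$ and $c$. In particular $|\kappa|\ll1/q$, and the mean of $|\kappa|$ is $O(q^{-3/2})$.

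We apply Proposition \ref{P:generic} with $c$ as the parameter. It gives $|\kappa|\ll q^{-3/2}$ apart from $O(q^{1/2})$ values of $c$ and $O(q)$ pairs $(\theta,\theta')$. The main part of \eqref{E:kappa} is therefore $O(q^{-3/2})$. Each excluded value of $c$ contributes $O(q^{-2})$. Each excluded pair contributes
$$
\ll q^{-1}\sum_c|\kappa_{\theta\theta'}(c)|^2\ll q^{-2}\sum_\psi N(\theta,\psi)N(\theta',\psi).
$$
This is $O(q^{-9/4})$ if $\theta$ or $\theta'$ is generic, and $O(q^{-2})$ for the $O(1)$ other pairs. The total is $O(q^{-5/4})$.
\end{proof}

\subsection{Squares of subspaces}

\begin{proof}[Proof of Theorem \ref{T:sub}]
Regard $X$ also as a symmetric vector of $V\otimes V$, so that $\la Z,X\otimes X\ra=\la Z^\natural X,X\ra$ for all $Z$. For each constituent $\sigma$ put
$$
t_\sigma=\la P_\sigma,X\otimes X\ra,\qquad a_\sigma=\|P_\sigma X\|^2 .
$$
These numbers are non-negative, with sums $k^2$ and $k$. We have $t_1=k/d$ and $a_1=k^2/d$, and $a_{\xi'}=0$ by Lemma \ref{L:square}. Let $t$ be the vector $(t_\sigma)_{\sigma\neq1,\St}$ and let $a$ be the vector $(a_\sigma)_{\sigma\text{ generic}}$. We shall bound $L=\|a\|_2+\|t\|_2$.

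Let $Z$ be the average of the $G$-conjugates of $X\otimes X$. Then $a_\sigma=\la P_\sigma^\natural,Z\ra$. The operator $P_\tau Z$ is positive, has trace $t_\tau$ and commutes with $G$, so $\|P_\tau Z\|^2\le t_\tau^2/\tau(1)$. Using \eqref{E:special} for $\tau=1,\St$ and \eqref{E:Bessel} for the sum of the other blocks, we get
\begin{equation}\label{E:at}
\|a\|_2\ll\|t\|_2+k^2q^{-1/2}.
\end{equation}

Label each generic constituent $\sigma$ by one of its characters in $\Xi$, and write $P_\sigma X=\sqrt{a_\sigma}\,v_\sigma$ with $v_\sigma$ a unit vector in that component. Put $b(\theta,\sigma)=\la P_\theta^\natural v_\sigma,v_\sigma\ra$. The eigenvalues of $P_\theta^\natural$ on this component have multiplicity $\gg q^3$, so $|b(\theta,\sigma)|\ll N(\theta,\sigma)^{1/2}$. The same reasoning for $G^3$ gives
\begin{equation}\label{E:bbb}
\Big|\sum_{\theta\in\Xi}b(\theta,\sigma_1)b(\theta,\sigma_2)b(\theta,\sigma_3)\Big|\ll\Phi(\sigma_1,\sigma_2,\sigma_3)^{1/2}.
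\end{equation}
Split $\sum_\sigma b(\theta,\sigma)a_\sigma=y_\theta+z_\theta$, where $z_\theta$ collects the terms with $(\theta,\sigma)\in\cE$. By Proposition \ref{P:sup},
$$
\|y\|_\infty\ll kq^{-1/2},\qquad\|z\|_1\ll k,\qquad\|z\|_2\ll q^{-1/8}L .
$$
Expanding $\la P_\theta^\natural X,X\ra$ and using \eqref{E:special}, we find $t_{\xi'}\ll|y_\eta|+k^2/q$ and
\begin{equation}\label{E:tyz}
0\le t_{\sigma_\theta}=y_\theta+z_\theta+O(k^2/q)\qquad(\theta\text{ generic}).
\end{equation}
Together with \eqref{E:at}, these estimates give
\begin{equation}\label{E:Ly}
L\ll\|y\|_2+k^2q^{-1/2},\qquad\|y\|_1\ll k^2 .
\end{equation}

We now estimate $\sum_\theta y_\theta^3$. The coefficient of $a_{\sigma_1}a_{\sigma_2}a_{\sigma_3}$ in it is always $O(q^{-1/2})$. It differs from the sum in \eqref{E:bbb} by the $O(1)$ terms in which some $(\theta,\sigma_i)$ lies in $\cE$. Such a term is $O(q^{-9/8})$ if this happens for one index $i$, and $O(q^{-3/4})$ if it happens for two. The triples for which it can happen for two indices form a thin set, and those for which it can happen for three form a very thin set. By Proposition \ref{P:triple}, the coefficient is therefore $O(q^{-1})$ outside a thin set, and $O(q^{-5/8})$ outside a very thin set. Hence
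$$
\sum_\theta y_\theta^3\ll k^3q^{-1}+kq^{-5/8}L^2+q^{-1/2}L^3 .
$$
By \eqref{E:tyz}, the sum of $|y_\theta|^3$ over the negative $y_\theta$ is
$$
\ll q(k^2/q)^3+\|y\|_\infty\|z\|_2^2+\|y\|_\infty^3\ll k^6q^{-2}+kq^{-3/4}L^2+k^3q^{-3/2},
$$
where the last term accounts for the non-generic $\theta$. Since $\|y\|_2^4\le\|y\|_1\|y\|_3^3$, it follows from \eqref{E:Ly} that
$$
L^4\ll k^5q^{-1}+k^3q^{-5/8}L^2+k^2q^{-1/2}L^3+k^8q^{-2}.
$$
Thus $L^2\ll k^{5/2}q^{-1/2}+k^3q^{-5/8}+k^4q^{-1}$. The middle term equals $(k^{8/3}q^{-1/2})^{3/4}(k^4q^{-1})^{1/4}$, which finishes the proof.
\end{proof}

\section{Point stabilizers and product-free sets}\label{S:PF}

Let $A\subseteq G$ have density $\alpha>0$. For a unitary representation $\rho$ put $\widehat A(\rho)=\E_{g\in A}\rho(g)$. Plancherel's formula reads $\sum_\rho\dim\rho\,\|\widehat A(\rho)\|^2=1/\alpha$, summed over the irreducible $\rho$. We write
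$$
M=\widehat A(\pi),\qquad\Delta(A)=d\,|\tr(M^2M^{\mathsf T})|,\qquad\beta=(\alpha q^3)^{-1/4},
$$
and $G_{xy}=\{g:gx=y\}$ for $x,y\in\Omega$. The symbol $\lesssim$ allows a factor $(\log q)^{O(1)}$.

\begin{lemma}\label{L:Gow}
If $A$ is product-free and $\alpha\ge q^{-4/5}$, then $\Delta(A)\ge1/2$.
\end{lemma}
\begin{proof}
This is Gowers's argument. Fourier inversion gives
$$
\sum_\rho\dim\rho\,\tr\big(\widehat A(\rho)^2\widehat A(\rho)^*\big)=0 .
$$
The trivial representation contributes $1$. By Plancherel's formula and Fact \ref{F:Ward}$(ii)$, the representations other than $1$ and $\pi$ contribute $O(\alpha^{-3/2}q^{-5/4})=o(1)$.
\end{proof}

\subsection{Spread sets}

\begin{lemma}\label{L:four}
If $Y\in\mathrm{End}(V)$ has rank at most $k$ and $\|Y\|_\op\le4$, then
$$
|\la M,Y\ra|\ll\beta\big(k^{2/3}q^{-1/8}+kq^{-1/4}+\omega(Y)\big),\quad\text{where }\ \omega(Y)^4=\sum_{x,y}\la Yu_x,u_y\ra^4 .
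$$
\end{lemma}
\begin{proof}
By Cauchy--Schwarz,
$$
\la M,Y\ra^2\le\la\widehat A(\pi\otimes\pi),Y\otimes Y\ra=\sum_\sigma\la P_\sigma\widehat A(\pi\otimes\pi),P_\sigma(Y\otimes Y)P_\sigma\ra .
$$
The trivial constituent contributes $\|Y\|^2/d\ll k/q^2$, which is acceptable since $\beta\ge q^{-3/4}$. By Plancherel's formula, $\sum_{\sigma\ne1}\|P_\sigma\widehat A(\pi\otimes\pi)\|^2\ll\beta^4$. By \eqref{E:St}, we have $\|P_\St(Y\otimes Y)P_\St\|\ll\omega(Y)^2$. Finally, write $Y=X'YX$ with orthogonal projections $X,X'$ of rank at most $k$. Then
$$
\|P_\sigma(Y\otimes Y)P_\sigma\|^2\ll\tr P_\sigma(X\otimes X)\cdot\tr P_\sigma(X'\otimes X'),
$$
and we conclude by Cauchy--Schwarz and Theorem \ref{T:sub}.
\end{proof}

The term $\omega(Y)$ can be large, but only if $Y$ is correlated with few of the vectors $u_x$. In that case we use instead that the entries of a signed permutation matrix are dominated by those of the underlying permutation matrix.

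\begin{proposition}\label{P:spread}
Suppose that $\alpha\ge q^{-4/5}$ and that $|A\cap G_{xy}|\le q^{1/6}|A|/|\Omega|$ for all $x,y$. Then $\Delta(A)\lesssim q^{-1/100}+\alpha^{-5/4}q^{-1}$.
\end{proposition}
\begin{proof}
Note that $\beta\le q^{-11/20}$. Since $Mu_x=\E_{g\in A}\pm u_{gx}$, the hypothesis and \eqref{E:lines} give
\begin{equation}\label{E:rows}
|Mu_x|^2+|M^{\mathsf T}u_x|^2\ll q^{-11/6},\qquad|\la Mu_x,u_y\ra|\ll q^{-1}.
\end{equation}
As a matrix on $\R^\Omega$, the operator $M\oplus\widehat A(\xi')$ is dominated entrywise by $\widehat A(\mathrm{Ind}_B^G1)$. The latter is the constant matrix $1/|\Omega|$ plus $\widehat A(\St)$. Both $\widehat A(\xi')$ and $\widehat A(\St)$ have norm $O(\beta^2)=O(1/q)$. Therefore
\begin{equation}\label{E:dom}
|\la Mu_x,u_y\ra|\ll q^{-2}+e_{xy},\qquad\text{with }\sum_{x,y}e_{xy}^2\le1 .
\end{equation}

Let $s_1\ge s_2\ge\cdots$ be the singular values of $M$. Fix $k$, and write $\Sigma=s_1+\dots+s_k=\la M\mathbf u,\mathbf u'\ra$ with isometries $\mathbf u,\mathbf u':\R^k\to V$.

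\smallskip\noindent\emph{Step 1: decomposition.} For a linear map $\mathbf z:\R^k\to V$ put $\nu(\mathbf z)=\sum_x|\mathbf z^{\mathsf T}u_x|^4$. By \eqref{E:l4}, $\nu(\mathbf u)\le2k^2$. For $0<r\le1$, let $\mathbf z_r$ minimize $\|\mathbf u-\mathbf z\|^2+\nu(\mathbf z)/(kr^2)$. Comparison with $\mathbf z=0$ shows that $\nu(\mathbf z_r)\le k^2r^2$. Differentiating gives
$$
\mathbf u-\mathbf z_r=r^{-1}H\mathbf z_r,\qquad H=\sum_xh_xu_xu_x^{\mathsf T},\qquad h_x=\frac{2|\mathbf z_r^{\mathsf T}u_x|^2}{kr},\qquad\|h\|_2\le2 .
$$
As $H$ is positive, each of $\mathbf z_r$, $\mathbf u-\mathbf z_r$ and $r^{-1/2}H^{1/2}\mathbf z_r$ has operator norm at most $1$. Define $\mathbf z'_{r'}$ and $h'$ from $\mathbf u'$ in the same way.

\smallskip\noindent\emph{Step 2: concentrated parts.} We claim that for $0<\delta<1$,
\begin{equation}\label{E:spiky}
|\la M(\mathbf u-\mathbf z_r),\mathbf u'-\mathbf z'_{r'}\ra|\ll\delta\Sigma+\frac{\sqrt k}{\delta q}\Big(\frac1{rr'}+\frac{q^{1/12}}{\min(r,r')}\Big).
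\end{equation}
Let $I_1$ be the set of $x$ with $h_x>\delta r$. Let $I_2$ be the set of the other $x$ with $\delta r/q<h_x\le1/(\delta rq)$, and let $I_0$ be the rest. Split $H=H_0+H_1+H_2$ accordingly, and put $\mathbf y_i=r^{-1}H_i\mathbf z_r$.

The points with $h_x\le\delta r/q$ contribute $O(\delta r)$ to $\|H_0\|_\op$, by \eqref{E:lines}. On the other points of $I_0$ we have $\max h_x\le\delta r$ and $\sum h_x\le4\delta rq$. The Gram matrix of the corresponding vectors $h_x^{1/2}u_x$ has operator norm at most $\max h_x+q^{-1}\sum h_x\ll\delta r$. Thus $\|\mathbf y_0\|_\op\ll\delta$, and deleting $\mathbf y_0$ and $\mathbf y_0'$ costs $O(\delta\Sigma)$.

The remainders $\mathbf y=\mathbf y_1+\mathbf y_2$ and $\mathbf y'=\mathbf y_1'+\mathbf y_2'$ have bounded operator norm, and
$$
\la M\mathbf y,\mathbf y'\ra=\la M\mathbf y_1,\mathbf y'\ra+\la M\mathbf y,\mathbf y_1'\ra-\la M\mathbf y_1,\mathbf y_1'\ra+\la M\mathbf y_2,\mathbf y_2'\ra .
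$$
We can write $\mathbf y_i=r^{-1/2}Q_i\mathbf c_i$, where $Q_i$ has columns $h_x^{1/2}u_x$ for $x\in I_i$, and $\|\mathbf c_i\|_\op\le1$. Also $\sum_{I_1}h_x\le4/(\delta r)$ and $\sum_{I_2}h_x\le4q/(\delta r)$. So \eqref{E:rows} and \eqref{E:dom} give
$$
\|MQ_1\|^2\ll\frac{q^{-11/6}}{\delta r},\quad\|M^{\mathsf T}Q_1'\|^2\ll\frac{q^{-11/6}}{\delta r'},\quad\|Q_i'^{\mathsf T}MQ_i\|^2\ll\frac{q^{-2}}{\delta^2rr'}\ \ (i=1,2).
$$
Cauchy--Schwarz now yields \eqref{E:spiky}, since a contraction of rank at most $k$ has norm at most $\sqrt k$.

\smallskip\noindent\emph{Step 3: summation.} Let $r$ run over the powers of two from $1$ down to $r_0\asymp1/q$, and put $\mathbf z_2=\mathbf u$. Then $\mathbf u$ is the sum of $\mathbf z_{r_0}$ and the pieces $\mathbf u_r=\mathbf z_{2r}-\mathbf z_r$. Each piece has operator norm at most $2$ and satisfies $\nu(\mathbf u_r)\ll k^2r^2$. For $Y=\mathbf u'_{r'}\mathbf u_r^{\mathsf T}$, Cauchy--Schwarz gives $\omega(Y)^4\le\nu(\mathbf u_r)\nu(\mathbf u'_{r'})$, while \eqref{E:l4} gives $\omega(Y)^4\ll\min(\nu(\mathbf u_r),\nu(\mathbf u'_{r'}))$. Writing $p=rr'$ and $p_0=\min(r,r')\le p^{1/2}$, we have
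$$
\omega(Y)\ll\min\big(kp^{1/2},\,k^{1/2}p_0^{1/2}\big).
$$
The same bound shows that Lemma \ref{L:four} suffices for the terms involving $\mathbf z_{r_0}$ or $\mathbf z'_{r_0}$. For each other term we use the better of Lemma \ref{L:four} and \eqref{E:spiky}, noting that $\mathbf u_r=(\mathbf u-\mathbf z_r)-(\mathbf u-\mathbf z_{2r})$. We take $\delta=c/\log^2q$ with $c$ small, so that the terms $\delta\Sigma$ add up to at most $\Sigma/2$. Bounding minima by weighted geometric means,
\begin{align*}
\min\Big(\beta\omega(Y),\frac{\sqrt k}{qp}\Big)&\ll(\beta kp^{\frac12})^{\frac13}(\beta k^{\frac12}p^{\frac14})^{\frac25}\Big(\frac{\sqrt k}{qp}\Big)^{\frac4{15}}\le k^{2/3}q^{-67/100},\\
\min\Big(\beta\omega(Y),\frac{\sqrt k}{q^{11/12}p_0}\Big)&\ll(\beta k^{\frac12}p_0^{\frac12})^{\frac23}\Big(\frac{\sqrt k}{q^{11/12}p_0}\Big)^{\frac13}\le k^{1/2}q^{-121/180}.
\end{align*}
Also $\beta q^{-1/8}\le q^{-27/40}$. Since $s_k\le\Sigma/k$, we arrive at
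$$
s_k\lesssim k^{-1/3}q^{-67/100}+\beta q^{-1/4}.
$$
Sum separately over the $k$ for which each of the two terms dominates, and use $d\sum s_k^2\le1/\alpha$. This gives
$$
\Delta(A)\le d\sum_ks_k^3\lesssim q^{-1/100}+\beta q^{-1/4}\alpha^{-1},
$$
as required.
\end{proof}

\subsection{Sets covered by few cosets}

\begin{proposition}\label{P:covered}
Suppose that $\alpha\ge q^{-4/5}$ and that $A$ is a disjoint union of $J$ sets $A_j\subseteq G_{x_jy_j}$, whose sizes are within a factor two of each other, with the pairs $(x_j,y_j)$ distinct. If $\Lambda=|\Omega|/J$ is at least $q^{1/6}/2$, then some $A'\subseteq A$ with $|A'|\gtrsim|A|$ satisfies $\Delta(A')\lesssim q^{-1/20}$.
\end{proposition}
\begin{proof}
Note that $\Lambda\le1/\alpha$. Classify each index $j$ dyadically by the number of indices sharing its source $x_j$, and by the number sharing its target $y_j$. Let $A'$ be the union of the sets in the largest class. Then there are $\vartheta$ and $\vartheta'$ such that this class has at most $1/\vartheta$ sources, each used at most $2\vartheta J$ times, and at most $1/\vartheta'$ targets, each used at most $2\vartheta'J$ times. From now on $M=\widehat{A'}(\pi)$.

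For $g\in A_j$ write $\pi(g)=\pm u_{y_j}u_{x_j}^{\mathsf T}+\pi(g)(I-u_{x_j}u_{x_j}^{\mathsf T})$. Averaging gives $M=M_0+M_1$, where
$$
M_0=\sum_jc_ju_{y_j}u_{x_j}^{\mathsf T},\qquad\sum_j|c_j|\le1,\qquad|c_j|\lesssim1/J .
$$
For any $Z$, Cauchy--Schwarz and Schur orthogonality on each coset $G_{x_jy_j}$ give $\la M_1,Z\ra^2\le J|B|\,\|Z\|^2/((d-1)|A'|)$. Here we use the irreducibility of $u_{x_j}^\perp$. Hence
$$
\|M_1\|\lesssim(\alpha\Lambda)^{-1/2}q^{-1}.
$$
We claim that $\|M_0\|\lesssim\Lambda^{1/2}q^{-1}$ and $\|M_0^2\|\lesssim\Lambda^{1/2}q^{-2}$.

If $\vartheta,\vartheta'<1/q$, then expanding with \eqref{E:lines} gives $\|M_0\|^2\lesssim q^{-2}+(\vartheta+\vartheta')/q+1/J\lesssim q^{-2}$, which is enough. Otherwise we may assume $\vartheta\ge1/q$, after transposing if necessary. Write $M_0=Q'Q^{\mathsf T}$, where for each source $x$ the matrix $Q$ has the column $u_x$, and $Q'$ has the column $\sum_{x_j=x}c_ju_{y_j}$. There are at most $1/\vartheta\le q$ sources, so $\|Q\|_\op\ll1$. By \eqref{E:lines}, $\|Q'\|^2\le(q+1)\sum c_j^2\lesssim\Lambda q^{-2}$. Each entry of $Q^{\mathsf T}Q'$ is $\lesssim\vartheta/q+1/J\lesssim\vartheta/q$, so $\|Q^{\mathsf T}Q'\|_\op\lesssim1/q$. This proves the claim.

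Expanding $\tr(M^2M^{\mathsf T})$, we obtain
$$
\Delta(A')\lesssim q^{-1}\big(\Lambda+\Lambda^{1/2}\alpha^{-1/2}+\Lambda^{-1/2}\alpha^{-1}+(\alpha\Lambda)^{-3/2}\big)\lesssim q^{-1/5}+q^{-1/20}.\qedhere
$$
\end{proof}

\subsection{The exponent of Babai and S\'os}

\begin{proof}[Proof of Theorem \ref{T:main}]
By enlarging $C$ we may assume that $m$ is large. Suppose that $A_0\subseteq G$ is product-free with density at least $q^{-4/5}(\log q)^{C_0}$, where $C_0$ is a large absolute constant.

Repeatedly remove from $A_0$ its largest remaining intersection with a coset $G_{xy}$. The sizes of the removed pieces do not increase. For some $s$, the union $A$ of the $J$ pieces with size in $[s,2s)$ satisfies $|A|\gg|A_0|/\log q$. By the greedy choice, every coset $G_{xy}$ meets $A$ in fewer than $2s\le2|A|/J$ elements.

If $|\Omega|/J\le q^{1/6}/2$, then Proposition \ref{P:spread} gives $\Delta(A)=o(1)$, provided $C_0$ is large enough. Otherwise Proposition \ref{P:covered} gives a subset $A'$ of density at least $q^{-4/5}$ with $\Delta(A')=o(1)$. Subsets of $A_0$ are product-free, so both conclusions contradict Lemma \ref{L:Gow}.

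Thus every product-free subset of $G$ has density less than $q^{-4/5}(\log q)^{C_0}$. Since $n\asymp q^7$, its size is at most $n^{31/35}(\log n)^C$.
\end{proof}

\end{document}
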